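# Strong-diameter padded decompositions of minor-free graphs with near-logarithmic padding

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $K_r$-minor-free graphs admit strong-diameter padded decompositions with padding parameter $O(\log r\log\log r)$, for balls of relative radius up to $1/\mathrm{polylog}\,r$. The best previous bound was $O(r)$, for relative radius up to $\Omega(1/r)$, and the lower bound is $\Omega(\log r)$. For balls of relative radius up to an absolute constant we obtain padding parameter $\tilde O(\log^2 r)$.

## 1. Introduction

Graphs are finite, with positive edge lengths $w$; edges of length zero can be contracted. The *strong diameter* of $Z\subseteq V(G)$ is the diameter of $G[Z]$, whereas its *weak diameter* is measured in $G$. A partition *cuts* a set if the set is not contained in one cluster.

A random partition into clusters of strong diameter at most $\Delta$ is a *strong $(\beta,\delta,\Delta)$-padded decomposition* if every closed ball $B_G(v,\gamma\Delta)$ with $\gamma\le\delta$ is uncut with probability at least $e^{-\beta\gamma}$. A *strong $(\beta,\delta)$-scheme* provides one for every $\Delta$.

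**Previous results.** Consider $K_r$-minor-free graphs. For weak diameter, the padding parameter $\beta$ was improved from $O(r^3)$ [KPR] to $O(r^2)$ [FT], then to $O(r)$ [AGGNT], and finally to $O(\log r)$ by Conroy and Filtser [CF]. Expanders show that $\Omega(\log r)$ is necessary [Bar].

For strong diameter, the first bound was exponential in $r$ and applied to pairs of vertices [AGMW]. It was followed by an $(O(r^2),\Omega(r^{-2}))$-scheme [AGGNT] and by Filtser's $(O(r),\Omega(1/r))$-scheme [Fil]. Conroy and Filtser record the latter as the state of the art, and I know of no later improvement. Even for treewidth $k$, the best strong bound independent of the number of vertices was $O(k)$; the $O(\log k)$ bound of [FFIKLMZ] is for weak diameter.

**New results.** We assume $r\ge16$ without loss of generality.

**Theorem 1.** There are absolute constants $C,\delta_0>0$ such that the following holds with $\beta=C\ln r\ln\ln r$. For every $K_r$-minor-free graph $G$ and every $\Delta>0$, there is a random partition into clusters of strong diameter at most $\Delta$ such that, for every vertex $v$:

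- **(a)** $\Pr[B_G(v,\gamma\Delta)\text{ is cut}]\le\beta\gamma+\beta^4\gamma^2$ for all $\gamma\ge0$;
- **(b)** $\Pr[B_G(v,\gamma\Delta)\text{ is not cut}]\ge\beta^{-2}e^{-\beta\gamma}$ for $0\le\gamma\le\delta_0$.

It can be sampled in expected polynomial time, using real arithmetic.

**Corollary 2.** Put $b=\ln r\ln\ln r$. Every $K_r$-minor-free graph admits:

1. a strong $(O(b),\Omega(b^{-3}))$-scheme;
2. a strong $(O(b^2),\Omega(b^{-2}))$-scheme;
3. a strong $(O(b^2\log b),\Omega(1))$-scheme;
4. for every $\Delta$, a random partition of strong diameter at most $\Delta$ that separates each pair $u,v$ with probability $O(b)\,d_G(u,v)/\Delta$.

Each of items 1–3 improves both parameters of [Fil] exponentially. In items 1 and 4 the parameter is optimal up to the factor $\log\log r$. Item 3 answers, with a much better bound, the question in [Fil] of whether a strong $(O(r),\Omega(1))$-scheme exists. All the bounds apply to treewidth $k$, with $r=k+2$. I do not obtain a strong $(O(\log r),\Omega(1))$-scheme.

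**Method.** We construct random sets that rarely split a small ball and whose vertices reach a center by short walks. These walks may leave the set, but only along a very short *tail*. We remove such sets for a constant amount of time and partition the remainder with a worse decomposition. We then glue the sets back along their tails, in reverse order. This halves the padding parameter as long as it exceeds $O(b)$.

Several ingredients are borrowed. We use strong reachability [KY] and its bound through shortest paths [HOQRS], and we assign vertices to the least element of a ball as in [LS, CKR]. The random sets combine reduced edge lengths, as in the cones of [EEST], with exponential shifts [MPX]. Repeating a construction on the vertices where it fails appears in [Fil].

## 2. Preliminaries

We use three published results about a $K_r$-minor-free graph $F$. All are constructive in expected polynomial time.

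**Fact A** [Fil]. $F$ has a strong $(O(r),\Omega(1/r))$-scheme. Hence a ball of radius $\gamma\Delta$ is cut with probability $O(r\gamma)$, for every $\gamma$.

**Fact B** (the sparse cover of [CF], with $\epsilon=1$). For every $\rho>0$ there is a family of sets of weak diameter at most $9\rho$ such that every ball of radius $\rho$ lies in one of the sets and every vertex lies in $O(r^4)$ of them.

**Fact C** (the buffered cop decomposition of [CCLMST], with radius 1). The vertices of $F$ can be partitioned into *supernodes*, arranged in a rooted forest, with the following properties. Here $\mathrm{dom}(X)$ is the subgraph induced by $X$ and its descendants.

- Of two adjacent supernodes, one is an ancestor of the other.
- Each supernode $X$ contains a *skeleton*, which is a union of at most $r$ shortest paths of $\mathrm{dom}(X)$. Every vertex of $X$ is within distance 1 of the skeleton in $F[X]$.
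- At most $r$ proper ancestors of $X$ are adjacent to $\mathrm{dom}(X)$. Every other proper ancestor $Y$ satisfies $d_{\mathrm{dom}(Y)}(Y,\mathrm{dom}(X))\ge1/r$.

When the target diameter is $\Delta$, we may delete edges longer than $\Delta$ and subdivide the others. The graph stays $K_r$-minor-free. Restricting a cluster to the original vertices does not increase its strong diameter.

A set $S$ *splits* a set $B$ if it contains some but not all of $B$. If an induced subgraph $F$ of $G$ contains $B_G(v,t)$, then this ball equals $B_F(v,t)$.

## 3. An ordering with few reachable parts

Consider an unweighted graph with linearly ordered vertices. Let $N(z,h)$ be the ball of radius $h$ around $z$. Let $\mathrm{SR}_h(z)$ be the set of vertices $y\le z$ reachable from $z$ by a walk of length at most $h$ whose other vertices are all $\ge z$. We use the following observation twice.

> $(*)$ If $y=\min N(z,h)$ and $u$ lies on a shortest $z$–$y$ path, then $u\ge y$ and $y=\min N(u,d(u,y))$. So, given $u$, there are at most $h+1$ possibilities for $y$.

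It holds because $y\in N(u,d(u,y))\subseteq N(z,h)$.

**Lemma 3.** Let $F$ be $K_r$-minor-free, with edge lengths at most $1/(4r)$. There is a partition $A_1,\dots,A_m$ of $V(F)$ into sets of weak diameter at most 81 with the following property. In the graph $\Lambda$ on $\{1,\dots,m\}$ that joins $i,j$ when $d_F(A_i,A_j)\le1$, we have $|\mathrm{SR}_h(i)|\le\kappa h$ for all $i$ and all $h\ge1$, where $\kappa=O(r^8)$.

*Proof.* **Cells.** Apply Fact C. In the skeleton of each supernode $X$, choose a maximal set of centers at pairwise $F[X]$-distance greater than 1. A shortest-path forest from these centers partitions $X$ into connected *cells* of radius at most 2. Order the cells so that those of a supernode precede those of its proper descendants.

Define an unweighted graph $\Gamma$ on the cells. Join $P\subseteq X$ and $P'\subseteq Y$ if $Y$ is $X$ or an ancestor of $X$, and $d_{\mathrm{dom}(Y)}(P,P')\le1/(2r)$. Put $h_0=9r$.

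(Γ1) *A path in $F$ of length at most 1 yields a $\Gamma$-walk of length at most $h_0$ between the cells of its ends, using only cells that meet the path.*

Indeed, break the path into at most $4r+1$ subpaths of length at most $1/(2r)$. Each subpath lies in the domain of the highest supernode it meets. A cell of that supernode on the subpath is equal or adjacent to the cells of both its ends.

(Γ2) *In $\Gamma$, $|\mathrm{SR}_h(P)|=O(r^2h)$.*

Let $P\subseteq X$, and consider a walk witnessing $P'\in\mathrm{SR}_h(P)$. A walk that leaves $\mathrm{dom}(X)$ enters a proper ancestor of $X$, whose cells precede $P$. So all cells before the last lie in $\mathrm{dom}(X)$.

The supernode $Y$ of $P'$ is therefore either $X$ or a proper ancestor with $d_{\mathrm{dom}(Y)}(Y,\mathrm{dom}(X))\le1/(2r)$. This leaves at most $r+1$ choices for $Y$. The center of $P'$ is within $\mathrm{dom}(Y)$-distance $5h+2$ of a fixed vertex of $P$. Each of the at most $r$ shortest paths in the skeleton of $Y$ contains $O(h)$ such centers, since they are more than 1 apart. This proves (Γ2).

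**Parts.** Apply Fact B with $\rho=9$. For each cell $P$, choose a cover set $U(P)$ that contains all cells within distance 1 of $P$. Let $\Gamma_U$ be the subgraph of $\Gamma$ induced by the cells contained in $U$. The *leader* of $P$ is
$$y(P)=\min N_{\Gamma_{U(P)}}(P,h_0).$$
A part is the union of all cells with the same pair $(U(P),y(P))$. It lies in $U(P)$, so its weak diameter is at most 81. Order the parts by their leaders, breaking ties arbitrarily.

Two kinds of $\Gamma$-walks from a cell $P$ have length at most $h_0$ and use only cells $\ge y(P)$. The first is a shortest path in $\Gamma_{U(P)}$ to $y(P)$. The second is the walk given by (Γ1) to any cell within distance 1 of $P$, because that walk lies in $\Gamma_{U(P)}$.

Now let $j\in\mathrm{SR}_h(i)$ in $\Lambda$, with $j\ne i$, and let $y$ be the leader of $A_i$. Concatenate walks of these two kinds along the witnessing walk. This gives a $\Gamma$-walk from $y$ to a cell $P$ of $A_j$ that uses only cells $\ge y$. Continue along a shortest path in $\Gamma_{U(P)}$ to $y(P)\le y$, and let $Q$ be the first cell $\le y$ on this last path. Then $Q\in\mathrm{SR}_{3h_0h}(y)$.

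By (Γ2) there are $O(r^3h)$ choices for $Q$. Given $Q$, there are $O(r^4)$ choices for $U(P)\supseteq Q$, and then at most $h_0+1$ choices for $y(P)$, by $(*)$. These determine $j$. ∎

An *$(n,h)$-chain from $z$* is a sequence of balls $N_k=N(z_k,h_k)$ in $\Lambda$, for $k=1,\dots,n$, such that $z_1=z$, the radii are integers $0\le h_k\le h$, and $d_\Lambda(z_k,z_{k+1})\le h_k+1$.

**Lemma 4.** Over all $(n,h)$-chains from a fixed $z$, the quantity $\min\bigcup_kN_k$ takes at most $(6\kappa(h+1)^2)^n$ values.

*Proof.* Put $m_0=z_0=z$ and $m_k=\min(N_1\cup\dots\cup N_k)$. Fix the set of indices $k$ with $m_k<m_{k-1}$; there are at most $2^n$ choices. Let $k$ be such an index, and let $j$ be the previous one, or 0 if there is none.

Follow shortest paths from $m_j$ to $z_j$, then through $z_{j+1},\dots,z_k$, and finally to $m_k$. This walk has length at most $(k-j+2)(h+1)$. Before $z_k$ it stays in the earlier balls, whose vertices are all $\ge m_j$. Thus its first vertex $u<m_j$ lies on the shortest path from $z_k$ to $m_k$, and $u\in\mathrm{SR}_{(k-j+2)(h+1)}(m_j)$.

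By $(*)$, the number of choices for $m_k$ given $m_j$ is at most
$$\kappa(k-j+2)(h+1)^2\le(3\kappa(h+1)^2)^{k-j}.$$
Multiply these bounds. ∎

## 4. Random sets with short tails

Fix $0<\varepsilon<1/4$ and a sufficiently large constant $C_\varepsilon\ge200$. Let $J,D,p$ be integers with
$$J\ge C_\varepsilon,\qquad 24J\le D\le e^J,\qquad p=\lceil C_\varepsilon\ln(rD)\rceil.\tag{1}$$
Let $F$ be as in Lemma 3.

A *piece* is a pair $(S,x)$ with $S\subseteq V(F)$ and $x\in V(F)$. A vertex $v\in S$ is *anchored* if $F$ contains an $x$–$v$ walk of length at most $14D$ whose vertices outside $S$ form an initial segment of length at most $3J$. This segment, which may be empty, is the *tail*.

**Proposition 5.** There is a measure $\mu_F$ on pieces, of total mass at most $2|V(F)|$, such that for every vertex $v$:

1. $\frac12\le\mu_F[v\in S]\le1$;
2. $\mu_F[S\text{ splits }B_F(v,t)]\le\phi t$ for all $t\le1/p$, where $\phi=C_1pJ/D$ and $C_1$ is an absolute constant;
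3. $\mu_F[v\in S\text{ and }v\text{ is not anchored}]\le\varepsilon$.

### 4.1 The sweep

Define
$$g(y)=\min\{\max\{1,y-3J\},\,D/J\},\qquad H(y)=\int_0^y\frac{dz}{g(z)}.$$
The function $g$ is nondecreasing, 1-Lipschitz and at least 1. Moreover $H(D)\le(3J+1)+\ln D+J\le6J$.

Take the partition of Lemma 3, choose $x_i\in A_i$, and put $F_i=F[A_i\cup\dots\cup A_m]$. We maintain a potential $\Phi:V(F)\to\mathbb R$, initially equal to $D$ everywhere.

There are stages $i=1,\dots,m$. Stage $i$ has two phases, the first with $\Sigma=\{x_i\}$ and the second with $\Sigma=A_i$. In each phase we repeat the following *step* while some vertex of $\Sigma$ has positive potential.

- Traversing an edge of $F_i$ from $a$ to $a'$ has *cost*
$$\frac{w(aa')+\Phi(a)-\Phi(a')}{g(\Phi(a))}.$$
- Let $c(v)$ be the least cost of a walk in $F_i$ from $\{u\in\Sigma:\Phi(u)>0\}$ to $v$. Put $\psi(v)=e^{-pc(v)}$, or $\psi(v)=0$ if there is no such walk.
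- The *random piece of the step* is $(S,x_i)$, where
$$S=\{v:\psi(v)\ge\xi,\ \Phi(v)>\theta\}$$
and $\xi\in(0,1]$ and $\theta\in[J,2J]$ are independent and uniform.
- Replace $\Phi$ by $\Phi-\psi/p$.

The evolution of $\Phi$ does not depend on $\xi$ or $\theta$. Let $\mu_F$ be $1/(pD)$ times the sum, over all steps, of the laws of their random pieces. When we discuss a step, $\Phi$ denotes the potential before the update.

**Invariants.** During stage $i$, the potential is 1-Lipschitz on the edges of $F_i$, so all costs are nonnegative. To check this inductively, let $s=w(aa')+\Phi(a)-\Phi(a')\ge0$. Since $g\ge1$ and $\psi\le1$,
$$\psi(a')\ge\psi(a)e^{-ps}\ge\psi(a)-ps.$$
The update changes $s$ to $s-(\psi(a)-\psi(a'))/p$, which is therefore nonnegative.

Each step lowers every positive potential in $\Sigma$ by $1/p$. So a stage has at most $2pD$ steps, which gives the bound on the total mass. Stage $j$ ends with $\Phi\le0$ on $A_j$.

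During stage $i$, every $v\in F_i$ satisfies
$$\Phi(v)\le d_F(v,A_1\cup\dots\cup A_{i-1}).\tag{2}$$
Indeed, a shortest path to this union that ends in $A_j$ lies in $F_j$. So (2) held at the end of stage $j$, and $\Phi$ never increases. Consequently, for $v\in F_i$,
$$\Phi(v)>t\ \Longrightarrow\ B_F(v,t)\subseteq F_i\ \text{ and }\ |\Phi(u)-\Phi(v)|\le t\ \text{ for all }u\in B_F(v,t).\tag{3}$$
The first phase ends with $\Phi(x_i)\le0$. By (3), $\Phi\le81$ on $A_i$ throughout the second phase.

For the rest of this section fix $v$. Call $\psi(v)/(pD)$ the *weight* of a step. It equals the drop in $\Phi(v)$ divided by $D$.

### 4.2 Proof of items 1 and 2

For fixed $\theta$, the steps with $\Phi(v)>\theta$ lower $\Phi(v)$ by a total amount in $[D-\theta,D-\theta+1/p]\subseteq[D/2,D]$. Averaging over $\theta$ gives item 1.

Let $B=B_F(v,t)$ with $t\le1/p$. By (3), $S$ can meet $B$ only in a step with $\Phi(v)>J-1$, and in such a step $B\subseteq F_i$. Write $g_v=g(\Phi(v))$. On $B$ we have $g(\Phi)\ge g_v/2$, so a shortest path between $v$ and $u\in B$ costs at most $4t/g_v$ in either direction. Hence
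$$e^{-4pt/g_v}\psi(v)\le\psi(u)\le e^{4pt/g_v}\psi(v),\qquad\text{where }4pt/g_v\le4.$$

There are two ways for $S$ to split $B$.

- The value $\xi$ lies between the minimum and maximum of $\psi$ on $B$. This has probability $O(\psi(v)pt/g_v)$.
- We have $\xi\le\max_B\psi$ and $|\theta-\Phi(v)|\le t$. This has probability $O(\psi(v)t/J)$, and is possible only when $g_v=1$.

So the step contributes $O(pt/D)\cdot(\psi(v)/p)/g_v$ to the measure in item 2. Since $g$ is nondecreasing, $(\psi(v)/p)/g_v$ is at most the drop in $H(\Phi(v))$. Over the relevant steps these drops sum to at most $H(D)\le6J$. This proves item 2.

### 4.3 Proof of item 3

In each step with $\psi(v)>0$, fix a cheapest walk $u_0,\dots,u_\ell=v$. Its *scaled length* is
$$q=\sum_{j=1}^{\ell}\frac{w(u_{j-1}u_j)}{g(\Phi(u_{j-1}))}.$$

**Cost controls scaled length.** We have $|1/g(y)-1/g(y')|\le|y-y'|/g(y)$ for all $y,y'$. For an edge $aa'$ of length $w\le1$, integration gives
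$$\frac{\Phi(a')-\Phi(a)}{g(\Phi(a))}\le H(\Phi(a'))-H(\Phi(a))+\frac{w}{2g(\Phi(a))}.$$
Sum this along the walk. Since $\Phi(u_0)>0$ and $\Phi(v)\le D$, we get $c(v)\ge q/2-H(D)$. Therefore
$$q\le2c(v)+12J.\tag{4}$$

**Few stages have short walks.** We claim that at most $(rD)^{O(q_0+1)}$ stages contain a step whose walk has scaled length at most $q_0$.

Consider such a step in stage $i$. For a vertex $u$ on its walk, put
$$h(u)=\lfloor(g(\Phi(u))-1)/82\rfloor,$$
and let $N_u$ be the $\Lambda$-ball of radius $h(u)$ around the part containing $u$.

This ball contains no index smaller than $i$. For $h(u)=0$ this holds because $u\in F_i$. Otherwise every part in the ball has a vertex within distance $82h(u)<\Phi(u)$ of $u$, and (2) applies.

Traverse the walk backwards and choose markers, starting with $y_1=v$. Let $y_{k+1}$ be the first vertex at distance at least $(h(y_k)+1)/4$ from $y_k$ along the walk. If there is none, take $u_0$ as the last marker.

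The segment from $y_k$ to $y_{k+1}$ has length at most $(h(y_k)+1)/2$, so it breaks into at most $h(y_k)+1$ subwalks of length at most 1. The balls $N_{y_k}$ therefore form a chain from the part of $v$, with radii at most $D$. The minimum of this chain is $i$, because $u_0\in A_i$.

Every segment but the last has length $s\ge g(\Phi(y_k))/332$. Along it, $g(\Phi)\le g(\Phi(y_k))+s\le333s$, so it contributes at least $1/333$ to the scaled length. The chain thus has at most $333q_0+2$ balls, and Lemma 4 proves the claim.

**Expensive steps have little weight.** By (4) and the claim, steps with $k\le c(v)<k+1$ occur in at most $(rD)^{C_2(k+J)}$ stages, for an absolute constant $C_2$. Their weight within one stage is at most $2e^{-pk}$. Hence the steps with $c(v)>\varepsilon J/2$ have total weight at most
$$\sum_{k\ge\varepsilon J/4}2(rD)^{C_2(1+4/\varepsilon)k}e^{-pk}\ \le\ \sum_{k\ge\varepsilon J/4}2e^{-k}\ \le\ \varepsilon/2,$$
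provided that $C_\varepsilon$ is large enough.

**Cheap steps usually anchor $v$.** Call a pair (step, $\theta$) *good* if $c(v)\le\varepsilon J/2$ and no edge of the walk satisfies $\Phi(u_{j-1})>\theta\ge\Phi(u_j)$.

An edge that satisfies this inequality for some $\theta\le2J$ has $g(\Phi(u_{j-1}))=1$. Its drop in potential is then at most its cost. So in a step with $c(v)\le\varepsilon J/2$, the value $\theta$ is bad with probability at most $\varepsilon/2$. The steps with $\Phi(v)>J$ have total weight at most 1. Averaging over $\theta$, we conclude:
$$\text{among the steps with }\Phi(v)>J,\text{ the pairs that are not good have weight at most }\varepsilon.\tag{5}$$

It remains to show that $v$ is anchored whenever the pair is good and $v\in S$. By (4), $q\le13J$, so the walk has length at most $13D$. All its vertices have $\psi\ge\psi(v)\ge\xi$. Its vertices outside $S$ are therefore exactly those with $\Phi\le\theta$, and they form an initial segment. On this segment $g=1$, so its length is its cost plus its gain in potential. This is at most $c(v)+\theta\le2J+J/8$.

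In the first phase $u_0=x_i$, and we are done. In the second phase $\Phi(u_0)\le81$, and we prepend a shortest $x_i$–$u_0$ path, which has length at most 81. This path avoids $S$: by (3), a vertex of $S$ on it would force $\Phi(u_0)>J-81>81$. The resulting walk has length at most $14D$, and its tail has length at most $3J$. This proves Proposition 5. ∎

### 4.4 Large balls

Call a step *high* if $\Phi(v)\ge D/2$. The high steps form an initial segment of the sweep.

**Lemma 6.** Let $B=B_F(v,t)$ with $t\le D/4$, and put $\alpha=e^{2pJt/D}$. Let $\mu'$ be the contribution of the high steps to $\mu_F$. Then
$$\mu'[S\cap B\ne\emptyset]\le\alpha,\qquad \mu'[B\subseteq S\text{ and }v\text{ is anchored}]\ge\frac1{4\alpha}.$$

*Proof.* In a high step, (3) gives $\Phi\ge D/4\ge6J$ on $B$, and so $g(\Phi)=D/J$ there. Thus $\psi(v)/\alpha\le\psi\le\alpha\psi(v)$ on $B$. The high steps have total weight in $[1/2,1]$, which gives the first bound.

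By (5), the good pairs among the high steps have weight at least $1/2-\varepsilon\ge1/4$. For such a pair, $\xi\le\psi(v)/\alpha$ implies that $B\subseteq S$ and that $v$ is anchored. ∎

## 5. Halving the padding parameter

Let $\mathsf P(\beta)$ be the following statement: for every $K_r$-minor-free graph and every $\Delta>0$, there is a random partition of strong diameter at most $\Delta$ that satisfies (a) with parameter $\beta$.

**Proposition 7.** There is an absolute constant $C_0$ such that $\mathsf P(\beta)$ implies $\mathsf P(\beta/2)$ for all $\beta\ge\beta_0:=C_0\ln r\ln\ln r$.

### 5.1 Parameters

Choose an absolute integer $T\ge1$ such that $M=8+448T$ satisfies $M^2e^{-T/2}\le1/32$. Set
$$\varepsilon=\frac1{8T},\qquad J=\lceil2\ln\beta\rceil,\qquad D=\lceil48\beta J\rceil,\qquad L=(2+112T)D.$$
Take $p$ and $\phi$ from Section 4. Rescale the input graph $G$ so that $\Delta=4L=MD$.

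We have $pJ=O((\ln r+\ln\beta)\ln\beta)$. By choosing $C_0$ large, we can make $pJ/\beta$ smaller than any prescribed absolute constant, for all $\beta\ge\beta_0$. We may therefore assume (1), together with
$$3JT\phi\le\tfrac18,\qquad 2T\phi\Delta+16\le\tfrac\beta4,\qquad p\Delta\le\tfrac{\beta^2}4,\qquad 6MpJ\le\beta.\tag{6}$$

Subdivide so that all edges have length at most $\min\{1/(4r),\beta^{-3}\}\le1/p$. By an *old partition* we mean a partition supplied by $\mathsf P(\beta)$ with diameter bound $D$.

An edge of length $w$ lies in a ball of radius $w$. Summing over the edges of a walk of length $\ell$ in an induced subgraph $F$ gives
$$\mu_F[S\text{ splits the walk}]\le\phi\ell,\qquad \Pr[\text{an old partition of }F\text{ cuts the walk}]\le2\beta\ell/D.\tag{7}$$
For $\ell\le3J$, the second bound is at most $1/8$.

### 5.2 The construction

Every cluster has a designated center. To *glue* a piece $(S,x)$, where $S$ is disjoint from the current clusters, proceed as follows.

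- If $x\in S$, open a cluster $Z=\{x\}$ with center $z=x$. If $x$ lies in an existing cluster, call that cluster $Z$ and its center $z$. In all other cases do nothing.
- If $Z$ was defined, draw a fresh uniform $R\in[L,2L]$. Add to $Z$ all $u\in S$ with $d_{G[Z\cup S]}(z,u)\le R$.

A shortest path from $z$ to an added vertex lies in the enlarged cluster. So gluing preserves the property that every cluster has strong radius at most $2L$, and hence strong diameter at most $\Delta$.

Suppose a ball of radius $t$ lies in $S$. The distances from $z$ to its vertices are either all infinite or differ by at most $2t$. So the added set splits it with probability at most $2t/L$.

A *round* acts on the graph induced by the unclustered vertices and creates its own clusters.

1. Run the following continuous-time process for time $T$. When the current graph is $F$, pieces $(S,x)$ arrive with intensity $\mu_F$, and an arrival replaces $F$ by $F-S$.
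2. Take an old partition of the remaining graph, and choose arbitrary centers.
3. Glue the removed pieces, in reverse order of removal.

Repeat rounds until every vertex is clustered.

### 5.3 Analysis

**Lemma 8.** A round clusters each of its vertices with probability at least $1/2$.

*Proof.* Fix a vertex $v$. During part 1 of the round we track a token $(u,Y)$, where $Y$ is a walk in the current graph that starts at $u$ and has length at most $3J$. Initially $u=v$ and $Y$ is trivial.

Suppose a piece $(S,x)$ meets $Y$. If it splits $Y$, or if $u$ is not anchored, the token *fails*. Otherwise the token *moves*: choose a walk that anchors $u$, and let $Y'$ be its tail. If $Y'$ is empty, the token *succeeds*. If not, the token becomes $(x,Y')$, which lies in the new current graph. A token still present at time $T$ succeeds if the old partition does not cut $Y$, and fails otherwise.

Whatever the history, Proposition 5 and (7) bound the rate of failure by $3J\phi+\varepsilon$ and the rate of moves by 1. Therefore:

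- the token fails before time $T$ with probability at most $T(3J\phi+\varepsilon)\le1/4$;
- it fails at time $T$ with probability at most $1/8$;
- it makes more than $8T$ moves with probability at most $1/8$, by Markov's inequality.

So with probability at least $1/2$ it succeeds within $8T$ moves. Assume this happens.

Consider a state $(u,Y)$ that is followed by $k$ moves. We show by induction on $k$ that $Y$ is placed in a single cluster, with $u$ within distance $D+14Dk$ of the center inside that cluster. For $k=0$, the old partition does this.

For $k\ge1$, let $(S,x)$ be the piece that contains $Y$. If the tail is empty, then $x$ is the center of a new cluster $Z$. Otherwise the tail was either removed after $S$ or never removed, so it was processed before $S$. By induction it lies in one cluster $Z$, with $x$ within distance $D+14D(k-1)$ of the center.

In both cases the anchoring walk lies in $Z\cup S$. Hence $u$ is within distance $D+14Dk$ of the center in $G[Z\cup S]$. All of $Y$ is within distance $D+112TD+3J\le L$, so all of $Y$ is added to $Z$. This completes the induction, and the initial state shows that $v$ is clustered. ∎

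*Proof of Proposition 7.* Let $B=B_G(v,t)$ with $t=\gamma\Delta$. If $t>1/p$, then $(\beta/2)^4\gamma^2>1$ by (6), and there is nothing to prove. So assume $t\le1/p$.

Consider a round that starts with all of $B$ unclustered. At its end, $B$ is either inside one cluster or still entirely unclustered, unless one of the following occurs.

- The first piece that meets $B$ splits it. This has probability at most $T\phi t$.
- A piece contains $B$, and gluing it splits $B$. This has probability at most $2t/L$.
- No piece meets $B$, and the old partition cuts it. Since $v$ is removed at rate at least $1/2$, this has probability at most $e^{-T/2}(\beta t/D+\beta^4t^2/D^2)$.

By Lemma 8, the expected number of rounds that start with $B$ unclustered is at most 2. Using (6) and the choice of $T$,
$$\Pr[B\text{ is cut}]\le(2T\phi\Delta+16)\gamma+2e^{-T/2}\left(M\beta\gamma+M^2\beta^4\gamma^2\right)\le\frac\beta2\gamma+\Big(\frac\beta2\Big)^4\gamma^2.\qquad∎$$

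Fact A gives $\mathsf P(2^j\beta_0)$ for some $j=O(\log r)$. Applying Proposition 7 $j$ times proves $\mathsf P(\beta_0)$.

## 6. Proof of Theorem 1 and Corollary 2

One more construction gives (a) and (b) simultaneously. Use the parameters of Section 5.1 with $\beta=\beta_0$, and compute the sweep once, for $F=G$.

1. Choose $\sigma\in\{1/2,1/4,\dots\}$, where the value $2^{-k}$ has probability $2^{-k}$.
2. Select each step independently with probability $\sigma/(pD)$, and draw its piece. Trim each selected set by deleting the sets selected earlier in the sweep.
3. Take an old partition of the graph induced by the vertices in no selected set. Then glue the trimmed pieces in reverse order.
4. Take an old partition of the graph induced by the vertices that are still unclustered.

All clusters have strong diameter at most $\Delta$. Let $B=B_G(v,t)$ with $t=\gamma\Delta$.

**Property (a).** Let $t\le1/p$. If no selected set splits $B$, then $B$ lies in one trimmed set or avoids them all. It is cut only if gluing splits it, or if the one old partition applied to it cuts it. So
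$$\Pr[B\text{ is cut}]\le\phi t+\frac{2t}L+\frac{\beta t}D+\frac{\beta^4t^2}{D^2}\le(M+1)\beta\gamma+M^2\beta^4\gamma^2.$$
For $t>1/p$ the right side exceeds 1.

**Property (b).** Let $\gamma\le\delta_0:=1/(4M)$, so that $t\le D/4$. Take $\alpha$ from Lemma 6. Condition on $\sigma$ taking its unique possible value in $(\frac1{8\alpha\beta},\frac1{4\alpha\beta}]$. This event has probability $\sigma$.

Suppose a given high step is selected, with a piece in which $B\subseteq S$ and $v$ is anchored. Fix an anchoring walk. All earlier steps are high, so the expected number of earlier selected sets that meet $B$ is at most $\sigma\alpha$.

A set that meets the walk either contains $v$ or splits the walk. So the expected number of other selected sets that meet the walk is at most $\sigma(1+14D\phi)\le\sigma\beta$. Since $\sigma(\alpha+\beta)\le1/2$, with probability at least $1/2$ there is no set of either kind.

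In that case the trimmed set contains $B$ and all of the walk except its tail, and the tail avoids every selected set. By (7), the tail is uncut in part 3 with probability at least $7/8$. Gluing then puts all of $B$ in one cluster, because $D+14D+D/4\le L$.

These events are disjoint for different steps, since the step in question gives the first selected set that meets $B$. Summing over the high steps with Lemma 6, and using $\alpha^3=e^{6MpJ\gamma}\le e^{\beta\gamma}$, we get
$$\Pr[B\text{ is not cut}]\ge\sigma\cdot\frac{\sigma}{4\alpha}\cdot\frac12\cdot\frac78\ge\frac1{640\beta^2\alpha^3}\ge\frac{e^{-\beta\gamma}}{640\beta^2}.$$
Hence both (a) and (b) hold with parameter $(M+1)\beta_0$.

**Running time.** We may assume $r\le\max\{16,|V(G)|+1\}$. The recursion has depth $O(\log r)$, and the diameter shrinks by the constant factor $M$ at each level. So it suffices to subdivide once, to edge length $\Delta/r^{O(1)}$.

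On $n$ vertices a sweep consists of at most $2pDn$ shortest-path computations, where $p,D\le r^{O(1)}$. A round has $O(n)$ arrivals in expectation, and the expected number of rounds is $O(\log(n+1))$. In Proposition 7, the expected total number of vertices passed to old partitions is at most $2e^{-T/2}n\le n$. The expected total size of the instances therefore does not grow with the depth, and the expected running time is polynomial. This proves Theorem 1. ∎

*Proof of Corollary 2.* Let $\beta$ be as in Theorem 1. We use $1-y\ge e^{-2y}$ for $0\le y\le1/2$.

1. For $\gamma\le\beta^{-3}$, property (a) bounds the cut probability by $2\beta\gamma$.
2. For $\gamma\le1/(2\beta^2)$, property (a) bounds it by $\beta^2\gamma$.
3. For $1/(2\beta^2)\le\gamma\le\delta_0$, the bound in (b) is at least $e^{-5\gamma\beta^2\ln\beta}$. Smaller values of $\gamma$ are covered by item 2.
4. Subdivide to edge length at most $\Delta/\beta^3$, and sum the bound of item 1 along a shortest path. ∎
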